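\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ham}{\mathfrak{ham}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Path}{\mathrm{Path}}
\newcommand{\Cyc}{\mathrm{Cyc}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tl}{\mathrm{tl}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The Loday--Quillen--Tsygan Theorem without Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a unital algebra in characteristic zero. We prove that the Loday--Quillen--Tsygan map identifies the homology of the Lie algebra $A$ itself with the symmetric algebra on the cyclic homology of $A$ if and only if $A$ has no finite dimensional representation. This proves Feigin's conjecture on the Lie algebra cohomology of the Weyl algebra. It also shows that the Gelfand--Fuks cohomology of formal Hamiltonian vector fields is infinite dimensional, and it applies to the star products of all nowhere vanishing Poisson structures.
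\end{abstract}
\maketitle

\section{Introduction and notations}
Let $k$ be a field of characteristic zero and $A$ a unital associative $k$-algebra. Write $\gl_N(A)$ for the $N\times N$ matrices over $A$, considered as a Lie algebra over $k$, and $\gl_\infty(A)$ for their union along the corner inclusions. Thus $\gl_1(A)$ is $A$ with the commutator bracket. We write $C(A)$ for the Chevalley--Eilenberg chain complex of $\gl_1(A)$ with trivial coefficients, $C^\lambda(A)$ for Connes' complex, which computes the cyclic homology $HC_\bullet(A)$, and $S$ for the graded symmetric algebra. There is a natural chain map
\[
\theta: C(A)\to S(C^\lambda(A)[1]),
\]
the sum over all ways of arranging the arguments in cycles. It is recalled in section \ref{sec:map}. The following theorem is due to Loday and Quillen \cite{LQ} and to Tsygan \cite{T1}, see also \cite[Chapter 10]{Loday}.

\begin{thm}[Loday--Quillen--Tsygan]
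\label{thm:lqt}
The maps $\theta$ for the algebras $M_N(A)$, followed by the matrix trace, define a quasiisomorphism from the chain complex of $\gl_\infty(A)$ to $S(C^\lambda(A)[1])$. Its restriction to $C(A)$ is $\theta$. In particular
\[
H_\bullet(\gl_\infty(A))\cong S(HC_\bullet(A)[1]).
\]
\end{thm}

For the algebras of deformation quantization the right hand side is known. It was computed by Feigin and Tsygan \cite{FT} for the Weyl algebra
\[
W_n=k\langle x_1,\dots,x_n,\partial_1,\dots,\partial_n\rangle
\]
of polynomial differential operators, and by Wodzicki \cite{Wod} for differential operators on a variety. For an arbitrary star product it is given by the formality theorem for cyclic chains, conjectured by Tsygan \cite{T2} and proved by Willwacher \cite{W}.

However, the Lie algebra of quantum observables is $\gl_1(A)$, not $\gl_\infty(A)$. The stability theorem of \cite{LQ} identifies the homologies of $\gl_N(A)$ and $\gl_\infty(A)$ only in degrees below $N$. For this reason the Lie algebraic proofs of the index theorem work with large matrices \cite{FT2, FFS}. Feigin \cite{F} conjectured that for $A=W_1$ the matrices can be dispensed with.

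The classical limit of this problem is older. Let $\ham_{2n}$ be the Lie algebra of formal Hamiltonian vector fields in $2n$ variables. The continuous cohomology of the Lie algebra of all formal vector fields is finite dimensional \cite{GF}. For $\ham_2$, Gelfand, Kalinin and Fuks \cite{GKF} found an unexpected class of degree $7$ by computer in 1972. Perchik \cite{P} detected many more classes by computing Euler characteristics, and Metoki found one of degree $9$, see \cite{KM}. To our knowledge it has remained open, even for $n=1$, whether $H^\bullet(\ham_{2n})$ is finite dimensional.

By a \emph{representation of dimension $d\geq 1$} of $A$ we mean a unital homomorphism $A\to M_d(K)$, where $K$ is any field containing $k$. Our main result says that such representations are the only obstruction to stability.

\begin{thm}
\label{thm:main}
Let $A$ be a unital $k$-algebra.
\begin{enumerate}
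\item Let $n\geq 1$. If $A$ has no representation of dimension less than $(n+1)^2$, then
\[
H_i(\gl_1(A))\to H_i(\gl_N(A))
\]
is an isomorphism for all $i\leq n$ and all $1\le N\leq\infty$.
\item The map $\theta$ is a quasiisomorphism if and only if $A$ has no finite dimensional representation.
\end{enumerate}
\end{thm}

We have not tried to optimize the bound $(n+1)^2$. The first consequence is Feigin's conjecture, in any number of variables.

\begin{cor}
\label{cor:weyl}
For $n\geq 1$ the cohomology of the Lie algebra $W_n$ is an exterior algebra with one generator in each of the degrees $2n+1,2n+3,2n+5,\dots$. More generally, let $D(Y)$ be the algebra of differential operators on a smooth connected affine complex variety $Y$ of dimension $n\geq1$. Then $H_\bullet(\gl_1(D(Y)))$ is the graded symmetric algebra on the space whose part of degree $i\geq 1$ is
\[
\bigoplus_{m\geq 0}H^{2n+1-i+2m}_{dR}(Y).
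\]
\end{cor}
\begin{proof}
A finite dimensional module over either algebra, over any field, is coherent over the functions and carries a connection. Hence it is locally free, and it is zero because its support is finite. So Theorem \ref{thm:main} applies. By \cite{FT}, $HC_i(W_n)$ is $k$ for $i=2n,2n+2,\dots$ and zero otherwise. By \cite{Wod}, $HC_i(D(Y))=\bigoplus_{m\geq0}H_{dR}^{2n-i+2m}(Y)$. Finally, the inclusion of $\gl_1$ in $\gl_\infty$ respects the product on cohomology.
\end{proof}

The second consequence answers the question about Hamiltonian vector fields. Let $q_n(j)$ be the number of partitions of $j$ into distinct odd parts of size at least $2n+1$. It is positive for every odd $j\geq 2n+1$, and it grows faster than any power of $j$.

\begin{cor}
\label{cor:gkf}
For every $n\geq1$ the continuous cohomology $H^\bullet(\ham_{2n})$ is infinite dimensional. More precisely, for all $j$,
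\[
\dim H^j(\ham_{2n})+\dim H^{j-1}(\ham_{2n})\geq q_n(j).
\]
\end{cor}
\begin{proof}
We use the spectral sequence that Feigin \cite{F} proposed for this problem. Let $P$ be the Lie algebra of polynomials in $2n$ variables under the Poisson bracket. Give a monomial of degree $d$ the weight $d-2$. Filtering $W_n$ by total degree minus two makes it a filtered Lie algebra with associated graded $P$. The induced filtration of $C(W_n)$ is exhaustive, and bounded below in each degree. Hence the associated graded of $H_j(\gl_1(W_n))$ is a subquotient of $H_j(P)$. Corollary \ref{cor:weyl} now gives $\dim H_j(P)\geq q_n(j)$.

Let $\mathfrak h=P/k$ be the polynomial Hamiltonian vector fields. Exterior multiplication by the central element $1$ gives an exact sequence of complexes
\[
0\to \Lambda^{\bullet-1}\mathfrak h\to\Lambda^\bullet P\to\Lambda^\bullet\mathfrak h\to0 .
\]
So $\dim H_j(P)\leq\dim H_j(\mathfrak h)+\dim H_{j-1}(\mathfrak h)$. Each weight component of $\Lambda^j\mathfrak h$ is finite dimensional, and the continuous cochains of $\ham_{2n}$ are the direct sum of the duals of these components. Therefore $H^j(\ham_{2n})$ and $H_j(\mathfrak h)$ have the same dimension.
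\end{proof}

\begin{rem}
Shoikhet \cite{Sh1} gave explicit formulas for cocycles on $W_n$. In \cite{Sh2} he reported two independent classes in $H^3(\gl_1(W_1))$, against Feigin's conjecture. That report is incompatible with Corollary \ref{cor:weyl}, which gives exactly one class. In the range of weights covered by the computation in \cite{GKF}, the Poisson algebra $P$ also has only one class of degree three. We use nothing from \cite{Sh1, Sh2}.
\end{rem}

Finally we treat star products. Here the natural chain complexes are the completed ones.

\begin{thm}
\label{thm:star}
Let $\star$ be a bidifferential star product on a smooth manifold $M$ whose Poisson structure vanishes nowhere. Let $k=\C((\hbar))$ and $A=(C^\infty(M)((\hbar)),\star)$. Then $\theta$ is a quasiisomorphism. It remains one if every tensor power $A^{\otimes j}$ is replaced by its completion $C^\infty(M^j)((\hbar))$.
\end{thm}

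Let $\pi$ be the formal Poisson structure that corresponds to $\star$ under Kontsevich's formality theorem \cite{K}. The morphism of \cite{W}, twisted by $\pi$, identifies the homology of the completed complex $C^\lambda(A)$ with that of
\[
\left(\Omega^\bullet(M)((\hbar))[u^{-1}],\ L_\pi+ud\right).
\]
So Theorem \ref{thm:star} turns the formality of cyclic chains into a statement about the Lie algebra of observables itself. Up to quasiisomorphism, its chain complex is the completed symmetric algebra on a complex whose homology is the cyclic Poisson homology of $M$, shifted by one.

\subsection{Structure of the Paper}
Section \ref{sec:map} constructs $\theta$ relative to an auxiliary algebra $B$, allowing open paths as well as cycles. Theorem \ref{thm:main} is proven in section \ref{sec:proof}, and Theorem \ref{thm:star} in section \ref{sec:star}. Signs and the results quoted from ring theory are collected in the appendix.

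The proof of Theorem \ref{thm:lqt} rests on the invariant theory of $\gl_N(k)$, which is not available for $N=1$. We replace it by the exactness of a complex of contractions over $B$ (Lemma \ref{lem:exact}). The model for this is Weyl's decomposition of tensors into traceless parts, see \cite{SS} for a homological account. The shortest relation argument in Lemma \ref{lem:simple} is adapted from Martindale \cite{M}.

\section{The Loday--Quillen--Tsygan Map}
\label{sec:map}
Fix a unital $k$-algebra $B$. All graphs are finite and bipartite, with vertex classes $L$ and $R$, and have no multiple edges. A \emph{matching} is a set of pairwise disjoint edges. For a matching $\mu$ of $G$, let $G/\mu$ be the graph obtained by removing the vertices of $\mu$ and all edges at them. Put
\[
E_G=\bigotimes_{v\in L}B\otimes\bigotimes_{w\in R}B^{\op}.
\]
An $E_G$-module is a vector space with commuting actions of $B$, one for each vertex. They are left actions for one vertex class and right actions for the other. For $x\in B$ let $x_v\in E_G$ be the copy of $x$ at the vertex $v$. For an edge $e=\{v,w\}$ with $v\in L$ let $\delta_e(x)=x_v-x_w$.

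\begin{defi}
Let $U$ be a left $E_G$-module. Its \emph{contraction} along a matching $\mu$ is the $E_{G/\mu}$-module
\[
U_\mu=U\Big/\sum_{e\in\mu,\ x\in B}\delta_e(x)U .
\]
The \emph{contraction complex} $K(G;U)$ has $\bigoplus_{|\mu|=s}U_\mu$ in cohomological degree $s$. Its differential is the alternating sum of the projections $U_\mu\to U_{\mu\cup e}$. The \emph{traceless part} of $U$ is
\[
U^{\tl}=H^0K(G;U)=\ker\Big(U\to\bigoplus_eU_e\Big).
\]
\end{defi}

We abbreviate $K(G)=K(G;E_G)$. This is a complex of right $E_G$-modules, and $K(G;U)=K(G)\otimes_{E_G}U$. Its terms are
\begin{equation}
\label{equ:terms}
(E_G)_\mu=\bigotimes_{e\in\mu}B\ \otimes\ E_{G/\mu},
\end{equation}
where each factor $B$ is the diagonal bimodule for the two vertices of $e$. In particular, if $U$ is projective over $E_G$ then $U_\mu$ is projective over $E_{G/\mu}$.

\begin{defi}
A \emph{$B$-ring} is a complex $I$ of $B$-bimodules in homological degrees $\geq0$, with an associative product $I\otimes_BI\to I$ that is a map of complexes of bimodules. It need not have a unit.
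\end{defi}

Let $I$ be a $B$-ring and $X=I[1]$. The product becomes a map $m:X\otimes_BX\to X$ of degree $-1$. We call the tensor factors of $X^{\otimes j}$ \emph{letters}. Let $G_j$ be the complete bipartite graph whose vertices are the $j$ left ends and the $j$ right ends of the letters. Then $X^{\otimes j}$ is an $E_{G_j}$-module. Contracting along an edge glues the right end of a letter to the left end of a letter, possibly the same one, by a tensor product over $B$.

A matching $\mu$ of $G_j$ thus arranges the letters into oriented cycles and $j-|\mu|$ oriented paths. A single path or cycle gives
\[
\Path=\bigoplus_{j\geq1}X^{\otimes_Bj},\qquad
\Cyc_B(I)=\bigoplus_{j\geq1}\left(X^{\otimes_Bj}/[B,X^{\otimes_Bj}]\right)_{\mathbb Z/j}.
\]
Decomposing an arrangement into its components, we get
\begin{equation}
\label{equ:D}
D:=\bigoplus_{j\geq0}\Big(\bigoplus_\mu(X^{\otimes j})_\mu\Big)_{S_j}=\bigoplus_{b\geq0}D^b,
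\qquad D^b=S(\Cyc_B(I))\otimes S^b(\Path).
\end{equation}
The differential on $D$ is that of $X$, plus the sum of $m$ over all edges of $\mu$ that join two different letters. It preserves the number $b$ of paths. On $\Path$ it is the bar differential, which is a bimodule map. On $\Cyc_B(I)$ it is the differential of Connes' complex relative to $B$.

The Chevalley--Eilenberg complex of $I$ is $C(I)=\bigoplus_j(X^{\otimes j})_{S_j}$. Its differential is that of $X$, plus the sum of $m$ over all ordered pairs of different letters. Define
\[
\Theta=(\Theta^b)_{b\geq0}:C(I)\to D
\]
by sending an element of $X^{\otimes j}$ to the sum of its images in all the $(X^{\otimes j})_\mu$.

\begin{lemma}
$\Theta$ is a chain map.
\end{lemma}
\begin{proof}
It clearly commutes with the differential of $X$. The other terms of $\Theta d$ are indexed by an ordered pair of letters $(a,a')$ and a matching $\mu$ for the $j-1$ letters that remain after merging $a$ and $a'$. The other terms of $d\Theta$ are indexed by a matching $\tilde\mu$ of $G_j$ and an edge of $\tilde\mu$ from a letter $a$ to a different letter $a'$. The merged letter has the left end of $a$ and the right end of $a'$. So adding the edge from $a$ to $a'$ to $\mu$ is a bijection between the two index sets, and corresponding terms are equal.
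\end{proof}

\subsection{Two remarks on the cyclic part}

\begin{rem}
For $B=k$ and $I=A$ we have $\Cyc_k(A)=C^\lambda(A)[1]$. Perfect matchings of $G_j$ are permutations, and $\Theta^0$ is the map $\theta$ of the introduction.
\end{rem}

\begin{rem}
\label{rem:morita}
$M_N(I)$ is an $M_N(B)$-ring, and its $j$-th tensor power over $M_N(B)$ is $M_N(k)\otimes I^{\otimes_Bj}$. Dividing by commutators with $M_N(B)$ replaces the first factor by $k$, through the trace. Hence the corner inclusion $I\to M_N(I)$ induces an isomorphism of complexes
\[
\Cyc_B(I)\cong\Cyc_{M_N(B)}(M_N(I)).
\]
It is compatible with the maps $\Theta^0$.
\end{rem}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}
We will compare both $C(A)$ and $C(M_N(A))$ with $S(\Cyc_B(I))$, for a suitable algebra $B$ and a resolution $I$ of $A$.

\begin{defi}
An algebra $B$ is \emph{$r$-admissible} if it is finitely generated, has a finite resolution by finitely generated projective $B$-bimodules, and has no representation of dimension less than $r$.
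\end{defi}

If $B$ is $r$-admissible, then so is $M_N(B)$. Indeed, the second condition is Morita invariant, and representations of $M_N(B)$ restrict to $B$.

\begin{lemma}
\label{lem:base}
Let $r\geq2$ and suppose that $A$ has no representation of dimension less than $r$. Then some noncommutative polynomial $f$ vanishes identically on matrices of size less than $r$ and takes the value $1$ on $A$. Moreover, there is a unital homomorphism $B\to A$ with $B$ $r$-admissible.
\end{lemma}
\begin{proof}
Consider the ideal of $A$ generated by the values of the standard polynomial $s_{2r-2}$. If it is proper, then $A$ has a simple quotient satisfying $s_{2r-2}=0$. By Kaplansky's theorem this quotient has a representation of dimension less than $r$, which is excluded. Hence
\[
1=\sum_\alpha a_\alpha\, s_{2r-2}(x_{\alpha,1},\dots,x_{\alpha,2r-2})\,a'_\alpha
\]
for finitely many elements of $A$. Replace each of these elements by a variable, and call the resulting polynomial $f\in k\langle z_1,\dots,z_p\rangle$. It vanishes on matrices of size less than $r$ by the Amitsur--Levitzki theorem.

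Let $B$ be obtained from $k\langle z_1,\dots,z_p\rangle$ by adjoining a two-sided inverse of $f$. It is finitely generated and maps to $A$. It has no representation of dimension less than $r$, since $f$ would be both zero and invertible there. A derivation of the free algebra with values in a $B$-bimodule extends uniquely to $B$. So the universal bimodule of differentials $\ker(B\otimes B\to B)$ is free on $dz_1,\dots,dz_p$, which gives the required resolution.
\end{proof}

Given $B\to A$, call a $B$-ring $I$ a \emph{resolution} of $A$ if it is a projective bimodule in each degree and comes with a quasiisomorphism of $B$-rings $I\to A$. The induced map $C(I)\to C(A)$ is then a quasiisomorphism, as one sees by filtering by the number of letters.

\begin{lemma}
\label{lem:res}
Resolutions exist. For any resolution, $\Path$ is contractible as a complex of $B$-bimodules.
\end{lemma}
\begin{proof}
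Take $I=\bigoplus_{j\geq1}(B\otimes Z\otimes B)^{\otimes_Bj}$ for a graded vector space $Z$. Start with $Z_0=A$, and inductively add generators of degree $q+1$ that kill the kernel of $H_q(I)\to H_q(A)$. The result is a free bimodule in each degree.

Now let $I$ be any resolution, and let $\epsilon\in I_0$ map to $1\in A$. Let $\ell$ be the operator on $\Path$ that multiplies the first letter by $\epsilon$ from the left. Then $\ell=dh+hd$, where $h$ inserts $\epsilon$ as a new first letter.

On the other hand, left multiplication by $\epsilon$ is a quasiisomorphism of the complex of right $B$-modules $I$. It remains one after tensoring with $I^{\otimes_B(j-1)}$, which is a bounded below complex of projective left modules. Filtering by the number of letters, we see that $\ell$ is a quasiisomorphism. So $\Path$ is acyclic. It is a bounded below complex of projective bimodules, hence contractible.
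\end{proof}

The main step is the following statement, whose proof we postpone.

\begin{lemma}
\label{lem:exact}
If $B$ is $r$-admissible and $G$ has at most $r$ edges, then $H^sK(G)=0$ for all $s>0$.
\end{lemma}

\begin{lemma}
\label{lem:compare}
Let $B$ be $(n+1)^2$-admissible, and let $I$ be a resolution of a unital algebra $A$ under $B$. Then
\[
\Theta^0:C(I)\to S(\Cyc_B(I))
\]
is an isomorphism on homology in degrees $\leq n$.
\end{lemma}
\begin{proof}
The ends of $b$ paths make $\Path^{\otimes b}$ a complex of $E_{G_b}$-modules. Define subcomplexes
\[
\Gamma^b=S(\Cyc_B(I))\otimes\left((\Path^{\otimes b})^{\tl}\right)_{S_b}\subset D^b .
\]
Then $\Gamma^0=S(\Cyc_B(I))$. For $b\geq1$ the complex $\Path^{\otimes b}$ is contractible over $E_{G_b}$ by Lemma \ref{lem:res}. The traceless part is an additive functor, so it preserves contractibility. Hence $\Gamma^b$ is acyclic for $b\geq1$.

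Filter $C(I)$ by the subcomplexes
\[
F^b=\ker\Theta^0\cap\dots\cap\ker\Theta^{b-1},\qquad F^0=C(I).
\]
On the part with $j$ letters $\Theta^j$ is injective, because it is the component of the empty matching. This part lies in degrees $\geq j$. So the filtration is finite in each degree.

Put $U=X^{\otimes j}$ and $s=j-b$. Taking $S_j$-coinvariants is exact, so the parts of $F^b$ and $\Gamma^b$ with $j$ letters are the coinvariants of
\[
F^bU=\{u\in U\mid u\mapsto0\in U_\mu\text{ whenever }|\mu|>s\}
\quad\text{and}\quad
\bigoplus_{|\mu|=s}(U_\mu)^{\tl},
\]
respectively. The projections map the first space to the second. Therefore $\Theta^b$ induces an injective chain map
\begin{equation}
\label{equ:gr}
F^b/F^{b+1}\to\Gamma^b .
\end{equation}

We claim that it is surjective on the part with $j\leq n+1$ letters. Let elements $u_\mu\in(U_\mu)^{\tl}$ be given for $|\mu|=s$, and put $u_\mu=0$ for $|\mu|>s$. This family is compatible with the projections. We extend it to smaller matchings by descending induction on their size.

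Suppose a compatible family is defined on all matchings of size greater than $t$, and let $|\mu|=t$. The elements $u_{\mu\cup e}$ form a $1$-cocycle of
\[
K(G_j/\mu;U_\mu)=K(G_j/\mu)\otimes_{E_{G_j/\mu}}U_\mu .
\]
The module $U_\mu$ is projective and the graph $G_j/\mu$ has at most $(n+1)^2$ edges. By Lemma \ref{lem:exact} the cocycle is a coboundary. That is, some $u_\mu\in U_\mu$ projects to all the $u_{\mu\cup e}$. At the end of the induction we obtain an element $u_\emptyset\in F^bU$ with the prescribed projections, which proves the claim.

Thus \eqref{equ:gr} is bijective in degrees $\leq n+1$, and is an isomorphism on homology in degrees $\leq n$. For $b\geq1$ this shows $H_i(F^b/F^{b+1})=0$ for $i\leq n$, and hence $H_i(F^1)=0$ for $i\leq n$. The case $b=0$ and the long exact sequence of $F^1\subset C(I)$ finish the proof.
\end{proof}

To prove Lemma \ref{lem:exact} we first check it for matrix algebras. We then show that a minimal counterexample would already be visible on a matrix algebra.

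\begin{lemma}
\label{lem:matrix}
Let $B=\End(V)$, where $\dim V$ is finite and at least the number of edges of $G$. Then $H^sK(G)=0$ for $s>0$.
\end{lemma}
\begin{proof}
As a left module, $E_G$ is a sum of copies of $\Sigma=V^{\otimes L}\otimes(V^*)^{\otimes R}$. So it suffices to treat $K(G;\Sigma)$. Contraction along an edge is the pairing $V\otimes V^*\to k$.

Choose a basis of $V$ and call its elements colours. Then $K(G;\Sigma)$ has a basis consisting of a matching $\mu$ together with a colouring of the unmatched vertices. The differential adds to $\mu$ an edge whose two ends are unmatched and have the same colour.

Assign distinct colours $c(e)$ to the edges. Call an unmatched vertex \emph{good} if its colour is $c(e)$ for some edge $e$ at that vertex. Give a basis element the weight
\[
2|\mu|+\#\{\text{good vertices}\}.
\]
Suppose that the differential adds $e$, and that the ends of $e$ have the colour $c$. Both ends are good exactly when $c=c(e)$, since $e$ is the only edge joining them. In that case the weight is unchanged, and otherwise it increases.

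So the weight defines a finite filtration. The associated graded differential adds $e$ only if both its ends have the colour $c(e)$. Extend the colouring of a basis element to a colouring $\chi$ of all vertices, by giving both ends of each $e\in\mu$ the colour $c(e)$. The graded differential preserves $\chi$.

For fixed $\chi$, let $\nu$ be the set of edges $e$ with both ends of colour $c(e)$. It is a matching, and the basis elements belonging to $\chi$ correspond to the subsets $\mu\subset\nu$. They span the augmented cochain complex of the simplex with vertex set $\nu$. This is acyclic if $\nu\neq\emptyset$, and concentrated in degree $0$ otherwise.
\end{proof}

Call a vector in an $E_G$-module \emph{$e$-central} if it is killed by $\delta_e(x)$ for all $x\in B$.

\begin{lemma}
\label{lem:simple}
Let $k$ be algebraically closed and uncountable, and let $B$ be finitely generated. Let $G$ be connected with at least two edges. Let $\Sigma$ be a simple right $E_G$-module that contains a nonzero $e$-central vector for every edge $e$. Then the actions at all vertices factor through a single quotient $\bar B\cong\End(V)$ of $B$, with $V$ finite dimensional.
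\end{lemma}
\begin{proof}
Let a two-sided ideal $J\subset B$ act at some vertex. Both $J\Sigma$ and the set of vectors killed by $J$ are submodules. Hence:
\begin{equation}
\label{equ:dich}
\text{either $J$ kills $\Sigma$, or $J\Sigma=\Sigma$ and $J$ kills no nonzero vector.}
\end{equation}
An ideal kills an $e$-central vector at one end of $e$ if and only if it does so at the other. By \eqref{equ:dich} and connectedness, the annihilator of $\Sigma$ in $B$ is the same at all vertices. Let $\bar B$ be the quotient of $B$ by this annihilator. It is a prime algebra, again by \eqref{equ:dich}.

Choose a vertex $v$ with two different edges $e=\{v,w\}$ and $e'=\{v,w'\}$. Replacing $B$ by $B^{\op}$ if necessary, assume that the action at $v$ is a left action, and write it as $xt$ for $x\in \bar B$, $t\in\Sigma$. Let $T\subset\Sigma$ be the space of $e'$-central vectors. It is stable under the actions at all vertices other than $v$ and $w'$. For $t\in T$, the action of $y$ at $w'$ sends $xt$ to $xyt$. So $\bar BT$ is a submodule, and equals $\Sigma$.

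We claim that the surjection $\bar B\otimes T\to\Sigma$ is bijective. Otherwise choose a relation
\[
a_1t_1+\dots+a_pt_p=0
\]
with $t_i\in T$ linearly independent, $a_i\in\bar B$ nonzero, and $p\geq1$ minimal. Let $\phi$ be any operator on $\bar B$ of the form $\phi(a)=\sum_\alpha x_\alpha ay_\alpha$. Acting at $v$ and $w'$, we get $\sum_i\phi(a_i)t_i=0$. Put $J=\bar Ba_1\bar B$. If $p=1$ then $J$ kills $t_1$, contradicting \eqref{equ:dich}. So $p\geq2$.

By minimality, $\phi(a_1)=0$ implies $\phi(a_2)=0$. Hence $g(\phi(a_1))=\phi(a_2)$ defines a bimodule map $g:J\to\bar B$. We have $\Sigma=J\Sigma=JT$, and we define
\[
\lambda:\Sigma\to\Sigma,\qquad\lambda\Big(\sum_\beta y_\beta t'_\beta\Big)=\sum_\beta g(y_\beta)t'_\beta\qquad(y_\beta\in J,\ t'_\beta\in T).
\]
This is well defined. Indeed, if $\sum y_\beta t'_\beta=0$, then for every $y\in J$
\[
y\sum_\beta g(y_\beta)t'_\beta=g(y)\sum_\beta y_\beta t'_\beta=0,
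\]
and \eqref{equ:dich} applies. The map $\lambda$ commutes with the actions at $v$ and $w'$ because $g$ is a bimodule map. It commutes with the other actions because they preserve $T$. By Dixmier's lemma $\lambda$ is a scalar. Then $a_2-\lambda a_1$ kills $T$, so $a_2=\lambda a_1$ by the argument used for $p=1$. Now
\[
a_1(t_1+\lambda t_2)+a_3t_3+\dots+a_pt_p=0
\]
is a shorter relation. This contradiction proves the claim.

Finally take a nonzero $e$-central vector, and write it as $\sum_i a_i\otimes t_i\in\bar B\otimes T$ with the $t_i$ linearly independent. Centrality says that for all $x$
\[
\sum_i xa_i\otimes t_i=\sum_ia_i\otimes t_ix,
\]
where $t_ix\in T$ denotes the action at $w$. So the $a_i$ span a nonzero finite dimensional left ideal of $\bar B$. A prime algebra acts faithfully on each nonzero left ideal. Hence $\bar B$ is finite dimensional and prime, and therefore a matrix algebra.
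\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exact}]
The hypothesis and the conclusion are compatible with field extensions. So assume that $k$ is algebraically closed and uncountable. We use induction on the number of edges. The complex of a disjoint union of graphs is the tensor product of their complexes, so we may assume that $G$ is connected. The statement is clear if $G$ has at most one edge. Assume that it has at least two.

Let $e$ be any edge, and let $G-e$ be the graph with this edge deleted and the same vertices. The matchings that contain $e$ span a subcomplex of $K(G)$. It is $B\otimes K(G/e)$ placed one degree higher, and the quotient is $K(G-e)$. By induction $K(G/e)$ and $K(G-e)$ have cohomology only in degree $0$. So $H^sK(G)=0$ for $s\geq2$, and there is a surjection of right $E_G$-modules
\[
B\otimes H^0K(G/e)\to Q:=H^1K(G).
\]
In particular $Q$ is generated by $e$-central vectors. This holds for every edge $e$.

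By \eqref{equ:terms} and admissibility, $K(G)$ is quasiisomorphic to a bounded complex of finitely generated projective modules. Its top cohomology $Q$ is therefore finitely generated. Suppose that $Q\neq0$. Then $Q$ has a simple quotient, and Lemma \ref{lem:simple} applies to it. We obtain a quotient $\bar B=\End(V)$ of $B$, and $\dim V\geq r$ by admissibility. Let $\bar E_G$ and $\bar K$ denote the algebra $E_G$ and the contraction complexes formed with $\bar B$. The simple quotient of $Q$ is an $\bar E_G$-module. Since $Q$ is the top cohomology, it follows that
\begin{equation}
\label{equ:nonzero}
H^1\big(K(G)\otimes^{\mathbb L}_{E_G}\bar E_G\big)=Q\otimes_{E_G}\bar E_G\neq0 .
\end{equation}

We compute the left hand side by the spectral sequence whose first page is
\[
\bigoplus_{|\mu|=s}\Tor_q^{E_G}((E_G)_\mu,\bar E_G)\qquad\text{in total degree }s-q.
\]
Put $R_q=\Tor_q^{B\otimes B^{\op}}(B,\bar B\otimes\bar B^{\op})$, so that $R_0=\bar B$. By \eqref{equ:terms} and the K\"unneth formula, the summand of $\mu$ is
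\[
\bigotimes_{e\in\mu}R_\bullet\ \otimes\ \bar E_{G/\mu}.
\]
The first differential adds an edge by means of the projection $\bar B\otimes\bar B^{\op}\to R_0$, and leaves the other factors alone. So it preserves the set $\nu\subset\mu$ of edges that carry a class in some $R_{q_e}$ with $q_e\geq1$. The first page is therefore a direct sum of complexes
\[
\bigotimes_{e\in\nu}R_{q_e}\ \otimes\ \bar K(G/\nu),
\]
in which the degree $0$ part of $\bar K(G/\nu)$ has total degree $\sum_{e\in\nu}(1-q_e)\leq0$. By Lemma \ref{lem:matrix}, the second page vanishes in positive total degrees. This contradicts \eqref{equ:nonzero}. Hence $Q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (1), Lemmas \ref{lem:base} and \ref{lem:res} give an $(n+1)^2$-admissible algebra $B$ mapping to $A$, and a resolution $I$ of $A$. For finite $N$, the $M_N(B)$-ring $M_N(I)$ is a resolution of $M_N(A)$. The corner inclusions give a commutative diagram
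\[
\begin{array}{ccccc}
C(A)&\longleftarrow&C(I)&\stackrel{\Theta^0}{\longrightarrow}&S(\Cyc_B(I))\\
\downarrow&&\downarrow&&\downarrow\\
C(M_N(A))&\longleftarrow&C(M_N(I))&\stackrel{\Theta^0}{\longrightarrow}&S(\Cyc_{M_N(B)}(M_N(I))).
\end{array}
\]
The horizontal maps on the left are quasiisomorphisms. Those on the right are isomorphisms on homology in degrees $\leq n$, by Lemma \ref{lem:compare}. The right vertical map is an isomorphism by Remark \ref{rem:morita}. This proves (1) for finite $N$. The case $N=\infty$ follows by taking the direct limit.

If $A$ has no finite dimensional representation, then (1) holds for all $n$, and $\theta$ is a quasiisomorphism by Theorem \ref{thm:lqt}. Conversely, let $\rho:A\to M_d(K)$ be a representation. Choose a $k$-linear map $\tau:K\to k$ with $\tau(1)=1$, and consider the cocycle
\[
(a_1,\dots,a_{2d+1})\mapsto\tau\left(\tr s_{2d+1}(\rho(a_1),\dots,\rho(a_{2d+1}))\right)
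\]
on $\gl_\infty(A)$. It vanishes on $\gl_1(A)$ by the Amitsur--Levitzki theorem. On $\gl_\infty(k)$ it is $d$ times the standard generator of degree $2d+1$, which is not a coboundary. So the map
\[
H_{2d+1}(\gl_1(A))\to H_{2d+1}(\gl_\infty(A))
\]
is not surjective, and $\theta$ is not a quasiisomorphism.
\end{proof}

\section{Proof of Theorem \ref{thm:star}}
\label{sec:star}
The statement for algebraic tensor products follows from Theorem \ref{thm:main} and the next lemma.

\begin{lemma}
The algebra $A$ of Theorem \ref{thm:star} has no finite dimensional representation.
\end{lemma}
\begin{proof}
Near each point there is a function $q$ with nonvanishing Hamiltonian vector field. On a suitable coordinate box we then have $\hbar^{-1}[q,\cdot]_\star=\partial_t+O(\hbar)$, up to a nonzero constant factor. Since $\partial_t$ is surjective on the smooth functions on the box, we can solve $[q,p]_\star=\hbar$ for a formal power series $p$, order by order.

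The manifold $M$ has finite covering dimension. So it is a union of finitely many open sets $M_i$, each of which is a disjoint union of open subsets of such boxes. In the algebra $C^\infty(M_i)((\hbar))$ the unit is thus a commutator. Taking traces, we see that this algebra has no finite dimensional representation.

Fix $r\geq2$. By Lemma \ref{lem:base} we have $1=f_i(x_{i,1},x_{i,2},\dots)$ in $C^\infty(M_i)((\hbar))$, where $f_i$ vanishes on matrices of size less than $r$. Let $\chi_i$ be a partition of unity subordinate to the $M_i$. Let $\eta_i$ be supported in $M_i$ and equal to $1$ near the support of $\chi_i$. The star product is local, so in $A$
\[
1=\sum_i\chi_i\star f_i(\eta_ix_{i,1},\eta_ix_{i,2},\dots).
\]
The right hand side vanishes in every representation of dimension less than $r$.
\end{proof}

For the completed complexes we show that the homotopies can be given by universal formulas. Fix $n\geq 1$ and a homomorphism $B\to A$ with $B$ $(n+1)^2$-admissible. For an algebra $A'$ under $B$, let $Z(A')$ be the mapping cone of $\theta$. Since $A'$ has no representation of dimension less than $(n+1)^2$, Theorems \ref{thm:lqt} and \ref{thm:main} give $H_i(Z(A'))=0$ for $i\leq n$. Each $Z_i(A')$ is a natural direct summand of a finite sum of tensor powers of $A'$.

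Call a natural operation between tensor powers \emph{elementary} if it is a finite linear combination of maps
\[
a_1\otimes\dots\otimes a_j\mapsto w_1\otimes\dots\otimes w_l,
\]
where the $w$'s are words in the $a$'s and in fixed elements of $B$, and each $a$ occurs exactly once in total. We use the same term for the induced operations on the summands $Z_i$. The differential of $Z$ is elementary.

\begin{lemma}
\label{lem:models}
There are elementary operations $h_i:Z_i\to Z_{i+1}$ for $i\leq n$ such that $dh_i+h_{i-1}d=\mathrm{id}$.
\end{lemma}
\begin{proof}
This is the method of acyclic models. Suppose that $h_{i-1}$ is constructed, starting from $h_{-1}=0$. Then $\mathrm{id}-h_{i-1}d$ is elementary and takes values in cycles. Precompose it with the projection to $Z_i$ from one of the tensor powers $(A')^{\otimes j}$. Evaluate the result on $a_1\otimes\dots\otimes a_j$ in the free product $F=B*k\langle a_1,\dots,a_j\rangle$. We get a cycle of $Z_i(F)$ that is multilinear in the $a$'s.

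The complex $Z(F)$ is graded by the degrees in the $a$'s, so this cycle has a multilinear primitive. Substituting elements of $A'$ for the $a$'s turns the primitive into an elementary operation $(A')^{\otimes j}\to Z_{i+1}(A')$. Doing this for each tensor power and restricting to the summand $Z_i$ defines $h_i$.
\end{proof}

An elementary operation on $A$ is built from permutations, star products of two tensor factors, and insertions of fixed elements of $A$. Each of these extends to an operator
\[
\sum_{s\geq-c}\hbar^sT_s:C^\infty(M^j)((\hbar))\to C^\infty(M^l)((\hbar))
\]
with continuous coefficients $T_s$. The span of the decomposable functions is dense in $C^\infty(M^j)$, so such an operator is determined by its values on them. Hence the identities of Lemma \ref{lem:models} hold on the completed cone, which is therefore acyclic in degrees $\leq n$. As $n$ was arbitrary, Theorem \ref{thm:star} follows. \qed

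\appendix
\section{Conventions and Quoted Results}
\subsection{Gradings and signs}
All complexes are graded homologically, except for the contraction complexes. The shift $I[1]$ raises degrees by one. Writing $\sigma x$ for the shift of $x\in I$, we put
\[
d(\sigma x)=-\sigma(dx),\qquad m(\sigma x\otimes\sigma y)=(-1)^{|x|}\sigma(xy).
\]
Associativity then reads $m(m\otimes1)+m(1\otimes m)=0$. To apply $m$ to an ordered pair of letters, one moves them to the front by the Koszul rule. The symmetric and cyclic groups also act by this rule. The sum of $m$ over the two orders of a pair is $(-1)^{|x|}\sigma[x,y]$, so that $C(I)$ is the usual Chevalley--Eilenberg complex.

Connes' complex $C^\lambda(A)$ has in degree $j-1$ the coinvariants of $A^{\otimes j}$ under the signed cyclic rotation, with the Hochschild differential.

For the contraction complex, order the edges of $G$. The projection $U_\mu\to U_{\mu\cup e}$ carries the sign $(-1)^a$, where $a$ is the number of edges of $\mu$ that precede $e$. Different orders give isomorphic complexes.

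\subsection{Results from ring theory}
The standard polynomial is
\[
s_p(x_1,\dots,x_p)=\sum_{\sigma\in S_p}\mathrm{sgn}(\sigma)\,x_{\sigma(1)}\cdots x_{\sigma(p)}.
\]
We use the following facts. For the first two see \cite[Chapter 1]{R}.
\begin{itemize}
\item \emph{Amitsur--Levitzki.} For $p\geq2d$, the polynomial $s_p$ vanishes on $d\times d$ matrices over a field.
\item \emph{Kaplansky.} A simple unital algebra that satisfies $s_{2d}=0$ has dimension $l^2$ over its centre, for some $l\leq d$. It therefore has a representation of dimension $l$.
\item \emph{Dixmier's lemma.} Let $k$ be algebraically closed and uncountable. Then every endomorphism of a simple module over a $k$-algebra of at most countable dimension is a scalar. Indeed, the endomorphisms form a division algebra of at most countable dimension, while $k(t)$ has uncountable dimension.
\end{itemize}

\begin{thebibliography}{99}

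\bibitem{F} B.~Feigin, \emph{The Lie algebras $\mathfrak{gl}(\lambda)$ and cohomologies of Lie algebras of differential operators}, Russian Math. Surveys 43 (1988), no.~2, 169--170.

\bibitem{FFS} B.~Feigin, G.~Felder and B.~Shoikhet, \emph{Hochschild cohomology of the Weyl algebra and traces in deformation quantization}, Duke Math. J. 127 (2005), 487--517.

\bibitem{FT} B.~Feigin and B.~Tsygan, \emph{Cohomologies of Lie algebras of generalized Jacobi matrices}, Funct. Anal. Appl. 17 (1983), 153--155.

\bibitem{FT2} B.~Feigin and B.~Tsygan, \emph{Riemann--Roch theorem and Lie algebra cohomology I}, Rend. Circ. Mat. Palermo (2) Suppl. 21 (1989), 15--52.

\bibitem{GF} I.~Gelfand and D.~Fuks, \emph{Cohomology of the Lie algebra of formal vector fields}, Izv. Akad. Nauk SSSR Ser. Mat. 34 (1970), 322--337.

\bibitem{GKF} I.~Gelfand, D.~Kalinin and D.~Fuks, \emph{Cohomology of the Lie algebra of Hamiltonian formal vector fields}, Funct. Anal. Appl. 6 (1972), 193--196.

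\bibitem{K} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003), 157--216.

\bibitem{KM} D.~Kotschick and S.~Morita, \emph{The Gel'fand--Kalinin--Fuks class and characteristic classes of transversely symplectic foliations}, arXiv:0910.3414.

\bibitem{Loday} J.-L.~Loday, \emph{Cyclic homology}, 2nd ed., Springer, 1998.

\bibitem{LQ} J.-L.~Loday and D.~Quillen, \emph{Cyclic homology and the Lie algebra homology of matrices}, Comment. Math. Helv. 59 (1984), 565--591.

\bibitem{M} W.~S.~Martindale, \emph{Prime rings satisfying a generalized polynomial identity}, J. Algebra 12 (1969), 576--584.

\bibitem{P} J.~Perchik, \emph{Cohomology of Hamiltonian and related formal vector field Lie algebras}, Topology 15 (1976), 395--404.

\bibitem{R} L.~Rowen, \emph{Polynomial identities in ring theory}, Academic Press, 1980.

\bibitem{SS} S.~Sam and A.~Snowden, \emph{Stability patterns in representation theory}, Forum Math. Sigma 3 (2015), e11.

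\bibitem{Sh1} B.~Shoikhet, \emph{Cohomology of the Lie algebras of differential operators: lifting formulas}, Amer. Math. Soc. Transl. Ser. 2, vol.~185, 1998.

\bibitem{Sh2} B.~Shoikhet, \emph{Lifting formulas, Moyal product, and Feigin spectral sequence}, preprint, 1998.

\bibitem{T1} B.~Tsygan, \emph{The homology of matrix Lie algebras over rings and the Hochschild homology}, Russian Math. Surveys 38 (1983), no.~2, 198--199.

\bibitem{T2} B.~Tsygan, \emph{Formality conjectures for chains}, Amer. Math. Soc. Transl. Ser. 2, vol.~194, 1999, 261--274.

\bibitem{W} T.~Willwacher, \emph{Formality of cyclic chains}, arXiv:0804.3887.

\bibitem{Wod} M.~Wodzicki, \emph{Cyclic homology of differential operators}, Duke Math. J. 54 (1987), 641--647.

\end{thebibliography}

\end{document}
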